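\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\MM}{\mathcal M}\newcommand{\NN}{\mathcal N}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Or}{\mathrm O}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Frac}{Frac}
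\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}\newtheorem{remark}[lemma]{Remark}

\begin{document}
\begin{center}
{\bf\Large Selmer groups and the standard $L$-value at $s=1$\\[1mm]
for Siegel cusp forms of arbitrary degree}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $F$ be a vector-valued Siegel eigenform of full level and any degree $n$, and let $\chi$ be a quadratic character for which $s=1$ is critical for the twisted standard $L$-function. Under hypotheses on the prime $p$, we prove the upper bound predicted by Bloch and Kato: the order of the $p$-primary Selmer group divides the $L$-value, normalized by the canonical period. The quotient is the square of the denominator needed to write $F$ as a combination of theta series. The main step is an $R=\mathbb T$ theorem for $\SO_{2n+2}$ at a parameter fixed by the outer automorphism.
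\end{abstract}

\tableofcontents

\section{Introduction}
Once a critical $L$-value is known to be algebraic up to a period, one wants to know what the resulting number measures. According to Bloch and Kato \cite{BK}, its prime factorization should record the orders of Selmer groups. For the standard $L$-function of a Siegel cusp form of degree $n$, algebraicity goes back to Harris and Sturm, and Horinaga, Pitale, Saha and Schmidt \cite{HPSS} prove it for a large class of vector-valued weights. Their theorem leaves out the point $s=1$ for quadratic twists, where algebraicity was recently treated by Horinaga and Kakuhama \cite{HK}. This paper is about the prime factorization of the value at that point.

For $n=1$ the standard $L$-function is the adjoint $L$-function. Its value at $s=1$ was related to congruences by Hida \cite{Hi81} and to Selmer groups by Flach \cite{Fl} and Wiles \cite{Wi}; see also \cite{DFG}, and \cite{DHI,TU} for quadratic twists. For $n=2$, X.~Zhang \cite{Zh18} obtains an identity between the twisted value and a Selmer group at ordinary primes, using the relation between $\SO_6$ and $\mathrm U_4$. For general $n$, Katsurada \cite{Ka} relates the denominators of standard $L$-values to congruences. The results below bound the Selmer group by the $L$-value in every degree.

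Let $F$ be a cuspidal Hecke eigenform for $\Sp_{2n}(\Z)$ of weight $k_1\ge\dots\ge k_n\ge n+2$, with no condition on parity, and put $a_i=k_i-i$. Let $\chi$ be the quadratic character of an odd fundamental discriminant $D$ with $(-1)^{n+1}D>0$. The sign condition says that $s=1$ is critical. If $n\equiv3\pmod 4$ we also allow $D=1$. Put
\[
 \Lambda(F,\chi)=\frac{L(1,F,\chi)}{\pi^{e}\langle F,F\rangle},\qquad e=n+1+a_1+\dots+a_n .
\]
Fix a prime $p$ and a finite extension $E/\Q_p$, with ring of integers $\OO$ and uniformizer $\varpi$, such that $F$ can be scaled to have Fourier coefficients in $\OO$, not all divisible by $\varpi$. We use this scaling (see Section~\ref{s:not}). Let $\sigma:G_\Q\to\GL_{2n+1}(\OO)$ be the standard Galois representation of $F$. Our hypotheses are the following.
\begin{enumerate}
\item[(H1)] $p>\max(2k_1,4n+3)$ and $p\nmid D$.
\item[(H2)] The eigenvalue of the Hecke operator $T(p)$ on $F$ is a $p$-adic unit.
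\item[(H3)] The group $H=\bar\sigma(G_{\Q(\zeta_p)})$ is absolutely irreducible, and every non-zero $\bar\F_p[H]$-submodule of $\bar\sigma\oplus\wedge^2\bar\sigma$ has a non-zero vector fixed by some element of $H$ with $2n+1$ distinct eigenvalues.
\end{enumerate}
In Section~\ref{s:theta} we attach to $\chi$ a genus of positive definite lattices of rank $2n+2$, and an $\OO$-module $\Theta_\chi$ of theta series of this genus with Fourier coefficients in $\OO$. Let $i(F,\chi)\ge0$ be the least integer $i$ such that $\varpi^iF\in\Theta_\chi$. We write $\Sel(T)=H^1_f(\Q,T\otimes E/\OO)$.

\begin{theorem}[Theorem \ref{t:main}]\label{t:intro}
Assume \textup{(H1)--(H3)}. Then $\Sel(\sigma\otimes\chi)$, $\Sel(\wedge^2\sigma)$ and $i(F,\chi)$ are finite, $\Lambda(F,\chi)$ is a non-zero algebraic number, and
\[
 \ord\Lambda(F,\chi)=\len\Sel(\sigma\otimes\chi)-\len\Sel(\wedge^2\sigma)+2\,i(F,\chi).
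\]
\end{theorem}

The representation $\wedge^2\sigma$ is the adjoint representation of $F$. Following Hida, we define the canonical period by
\[
 \Omega_F=\pi^e\langle F,F\rangle\,\varpi^{-\len\Sel(\wedge^2\sigma)} .
\]
It does not depend on $\chi$. With this period the Bloch--Kato formula reads
\begin{equation}\label{e:BK}
 \len\Sel(\sigma\otimes\chi)=\ord\bigl(L(1,F,\chi)/\Omega_F\bigr).
\end{equation}

\begin{corollary}\label{c:intro}
Assume \textup{(H1)--(H3)}.
\begin{enumerate}
\item The left side of \eqref{e:BK} is at most the right side, and the two are congruent modulo $2$.
\item The formula \eqref{e:BK} holds if and only if $F\in\Theta_\chi$. It holds whenever its right side is at most $1$.
\item If $\chi_1,\chi_2$ are two characters as above, then
\[
 \ord\frac{L(1,F,\chi_1)}{L(1,F,\chi_2)}\equiv\len\Sel(\sigma\otimes\chi_1)-\len\Sel(\sigma\otimes\chi_2)\pmod 2 .
\]
\end{enumerate}
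\end{corollary}

\begin{remark}
We do not prove \eqref{e:BK} in general. Part 2 shows that what remains is an integral form of the classical basis problem. Nor do we compare $\Omega_F$ with a motivic period. Part 3 involves no period, and it produces non-zero Selmer classes whenever the ratio has odd valuation.
\end{remark}

\begin{remark}
Hypothesis (H2) is weaker than ordinarity for the Borel subgroup. Hypothesis (H3) holds if $H=\Omega_{2n+1}(\F_{p^r})$, and also for symmetric powers. Indeed, let $f$ be an elliptic eigenform of level one and weight $w$. By \cite{NT,Ar} there is an $F$ of weight $k_i=(n+1-i)(w-1)+i$ whose standard $L$-function is $L(s,\mathrm{Sym}^{2n}f)$. The theorem applies to it at every ordinary prime $p>2n(w-1)+2$, prime to $D$, at which the residual image of $f$ contains $\SL_2(\F_p)$.
\end{remark}

We now describe the proof. The form $F$ has a theta lift $\varphi$ to a definite orthogonal group in $2n+2$ variables, with Galois representation $\rho=\sigma\oplus\chi$. We scale $\varphi$ to be primitive. Its lift back to $\Sp_{2n}$ is a multiple $\kappa F$, and the Rallis inner product formula gives
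\begin{equation}\label{e:idea}
 \kappa^2=\Lambda(F,\chi)\,[\varphi,\varphi]
\end{equation}
up to a unit (Proposition~\ref{p:rallis}). The adjoint representation of $\rho$ is $\wedge^2\sigma\oplus(\sigma\otimes\chi)$. Suppose that the orthogonal modular forms congruent to $\varphi$ form a free module over the deformation ring $R$ of $\bar\rho$, and that $R$ is a complete intersection. Then $[\varphi,\varphi]$ measures both Selmer groups. Moreover, the theta lift factors through the largest reducible quotient of $R$, and this forces $\kappa$ to be divisible by the order of $\Sel(\sigma\otimes\chi)$. The theorem follows from \eqref{e:idea}.

The idea of comparing two congruence ideals along a functorial lift is due to Hida; see \cite{HT,TU}. Its combination with the Rallis formula is the strategy of \cite{Zh18} for $n=2$. Patching for orthogonal groups is developed in \cite{Zh24,PW}.

The difficulty in our situation is that $\bar\rho$ is fixed by the outer automorphism of $\SO_{2n+2}$. Traces therefore generate only the ring of invariants $R^+$ of an involution, while $\Sel(\sigma\otimes\chi)$ lives in the odd part of the tangent space. In addition, the endoscopic classification identifies local parameters only up to the outer automorphism, separately at each prime. We patch with the action of $R^+$ alone, and then recover the odd part of the ring from the diamond operators at two auxiliary primes (Theorem~\ref{t:RT}). A second difficulty is that $\rho$ has the Hodge--Tate weight $0$ twice. We use (H2) to reach this weight by congruences from regular ones.

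\subsection{Notation}\label{s:not}
We put $m=n+1$ and $\lambda=(k_1-m,\dots,k_n-m,0)$. We fix an isomorphism $\bar\Q_p\simeq\C$, and write $x\doteq y$ if $x/y$ is an algebraic number that is a $p$-adic unit. The valuations $\ord$ and $v$ satisfy $\ord\varpi=v(p)=1$. We write $\len$ for length over $\OO$, and $\F$ for the residue field. We allow ourselves to replace $E$ by an \emph{unramified} extension, which changes no term in Theorem~\ref{t:intro}.

A modular form $F$ of weight $(k_1,\dots,k_n)$ takes values in the representation $r_k$ of $\GL_n(\C)$ with this highest weight. Let $F^0$ be its highest weight coordinate, and let $f(g)$ be the same coordinate of $r_k(J(g,iI_n))^{-1}F(g\cdot iI_n)$. By the Fourier coefficients of $F$ we mean those of $F^0$; for our eigenform we take them to be real algebraic numbers. We put $\langle F,F\rangle=\int|f|^2dg$, integrated over $\Sp_{2n}(\Z)\backslash\Sp_{2n}(\R)$. Here $dg$ is the product of $\det(Y)^{-n-1}dX\,dY$ and the probability measure on $\mathrm U(n)$.

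If $1,\alpha_{\ell,1}^{\pm1},\dots,\alpha_{\ell,n}^{\pm1}$ are the Satake parameters of $F$, then
\[
 L(s,F,\chi)=\prod_{\ell\nmid D}\Bigl[(1-\chi(\ell)\ell^{-s})\prod_{i=1}^n(1-\chi(\ell)\alpha_{\ell,i}\ell^{-s})(1-\chi(\ell)\alpha_{\ell,i}^{-1}\ell^{-s})\Bigr]^{-1}.
\]
In these terms (H2) says that $\sum_i|v(\alpha_{p,i})|=\sum_ia_i$.

The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and $G_\ell\supset I_\ell$ denote decomposition and inertia groups. By \cite{Ar} and \cite[Theorem 2.1.1]{BLGGT}, there is a semisimple $\sigma$ attached to $F$. It is unramified outside $p$, its Frobenius eigenvalues are the Satake parameters, and it is crystalline with weights $0,\pm a_i$. If $\sigma$ is irreducible, then $F$ transfers to a cuspidal representation of $\GL_{2n+1}$, and complex conjugation has trace $\pm1$ on $\sigma$ \cite{Tay}. Under (H3), $\sigma$ takes values in $\SO_{2n+1}(\OO)$.

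\section{Theta series and Petersson norms}\label{s:theta}
In this section we construct an integral theta lift and compute its Petersson norm up to a $p$-adic unit.

\subsection{The genus of lattices}
We need a positive definite quadratic space $V$ over $\Q$ of dimension $2m$ and discriminant $D$, with an even lattice $L$ such that
\begin{itemize}
\item $L_\ell$ is self-dual for $\ell\nmid D$;
\item for $\ell\mid D$, $L_\ell$ is the sum of a unimodular lattice of rank $1$ and an $\ell$-modular lattice of rank $2n+1$.
\end{itemize}
For $D=1$ we take $L=E_8^{m/4}$. If $\ell\mid D$, both local spaces of discriminant $D$ contain a lattice of the required kind, so one Hasse invariant can be chosen to satisfy the product formula. The group $G=\SO(V)$ is quasi-split at every prime. Put $\tilde K=\prod\Or(L_\ell)$ and $K=\prod K_\ell$, where $K_\ell=\SO(L_\ell)$.

We use the Weil representation $\omega$ of $\Sp_{2n}\times\Or(V)$ on Schwartz functions on $V^n$. For $\ell\nmid D$, let $\Phi_\ell$ be the characteristic function of $L_\ell^n$. For $\ell\mid D$, the quotient $U=L_\ell^\vee/L_\ell$ is a quadratic space of dimension $2n+1$ over $\F_\ell$. The Schwartz functions that come from $U^n$ form a space stable under $\Sp_{2n}(\Z_\ell)\times\Or(L_\ell)$.

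\begin{lemma}\label{l:Phi}
Let $\ell\mid D$. The functions on $U^n$ on which $\SO(U)$ acts by the spinor norm form a line, spanned by a function $\Phi_\ell$ with values in $\{0,\pm1\}$. This function is fixed by $\Sp_{2n}(\Z_\ell)$, and $\langle\omega(g)\Phi_\ell,\Phi_\ell\rangle=0$ for $g\notin\Sp_{2n}(\Z_\ell)$. Moreover $\|\Phi_\ell\|^2\doteq\prod_{j=1}^n(1-\ell^{-2j})$.
\end{lemma}
\begin{proof}
Let $x\in U^n$ span the subspace $Y$. Then $Y^\perp$ contains a non-degenerate subspace of dimension $2n+1-\dim Y-\dim(Y\cap Y^\perp)$. This is at least $2$ unless $x$ is a basis of a maximal isotropic subspace. The spinor norm is surjective on the special orthogonal group of a plane, so our functions are supported on such bases. These bases form one orbit with unipotent stabilizers, and their number is a power of $\ell$ times $\prod_j(\ell^{2j}-1)$. This gives the line and the norm.

The group $\Sp_{2n}(\Z_\ell)$ acts on the line by a character. The character is trivial on the Siegel unipotent subgroup, since the support is isotropic, so it is trivial. By the Cartan decomposition, it remains to consider $g$ in the Siegel Levi subgroup given by $a=\mathrm{diag}(\ell^{e_1},\dots,\ell^{e_n})$ with $e_1>0$. If $x\in(L^\vee_\ell)^n$, the first component of $xa$ lies in $L_\ell$, and so $\Phi_\ell(xa)=0$.
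\end{proof}

Put $\Phi=\otimes_\ell\Phi_\ell$. Let $\nu$ be the composite of $\chi$ with the spinor norm. It is an automorphic character of $\Or(V)$, trivial at infinity. The function $h\mapsto\nu(h)\Phi(h^{-1}x)$ transforms on the right by a quadratic character $\eta=\prod\eta_\ell$ of $\tilde K$, with $\eta_\ell=1$ for $\ell\nmid D$. For $\ell\mid D$, the group $K_\ell$ is a special maximal compact subgroup. Its parahoric subgroup $K^0_\ell$ has index $2$ and reductive quotient $\SO(U)$. On $K_\ell^0$ the character $\nu$ is the spinor norm of $\SO(U)$, so $\eta_\ell$ is trivial there.

\subsection{Orthogonal modular forms}\label{s:forms}
Let $W$ be the $\OO$-module of pluriharmonic polynomials $w$ on $(L\otimes\OO)^n$ such that $w(xb)=\prod b_{ii}^{\lambda_i}w(x)$ for upper triangular $b$. By \cite{KV} it is a lattice in the irreducible representation of $G$ of highest weight $\lambda$, and $\Or(V)$ acts on this representation.

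The Fischer form $(w,w')=(w(\partial)w')(0)$ is perfect on $W$. Indeed, by (H1) the weight $\lambda$ lies in the lowest alcove, so $W/\varpi$ is irreducible. The highest and lowest weight vectors given by products of minors pair to the product of the hook lengths of $\lambda$, and each hook length is less than $p$.

Define
\[
 \MM=\{\varphi:G(\Q)\backslash G(\A_f)\to W\ \mid\ \varphi(hu)=\eta(u)u_p^{-1}\varphi(h)\text{ for }u\in K\}.
\]
We write $\MM(K')$ for the analogous module of level $K'\subset K$. The finite groups $\Gamma_h=G(\Q)\cap hKh^{-1}$ have order prime to $p$, because $p-1>2m$. Hence
\[
 [\varphi,\varphi']=\sum_{h\in G(\Q)\backslash G(\A_f)/K}|\Gamma_h|^{-1}(\varphi(h),\varphi'(h))
\]
is a perfect pairing on $\MM$.

Extend $\varphi$ to $\Or(V)(\Q)G(\A_f)$ by left invariance. Choose $u\in\tilde K$ with determinant $-1$ at every prime, and put $(c\varphi)(h)=\eta(u)u_p\varphi(hu)$. Then $c$ is an involution of $\MM$ that preserves the pairing. Its fixed part $\MM^+$ is the module of forms on $\Or(V)$ of level $(\tilde K,\eta)$. For $\varphi\in\MM^+$, put
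\[
 \theta(\varphi)^0(Z)=\sum_h\frac{\nu(h)}{|\Gamma_h|}\sum_{x\in V^n}\Phi(h^{-1}x)\,\varphi(h)(h_p^{-1}x)\,e^{\pi i\tr((x,x)Z)} .
\]
By \cite{KV} and Lemma~\ref{l:Phi}, this is the highest weight coordinate of a holomorphic modular form $\theta(\varphi)$ of weight $(k_1,\dots,k_n)$ and full level. Its Fourier coefficients lie in $\OO$. We define $\Theta_\chi=\theta(\MM^+)$.

For $\ell\nmid D$, an eigenform in $\MM$ has a Satake parameter $c_\ell\in\Or_{2m}(\C)$ of determinant $\chi(\ell)$. The coefficients of $\det(X-c_\ell)$ are given by self-adjoint Hecke operators that commute with $c$, and these preserve $\MM$ if $\ell\ne p$. If $\varphi$ is an eigenform and $\theta(\varphi)\ne0$, then $\theta(\varphi)$ is an eigenform, and
\begin{equation}\label{e:eichler}
 c_\ell(\varphi)=c_\ell(\theta(\varphi))\oplus\chi(\ell).
\end{equation}
This is the commutation relation of \cite{Ra}, twisted by $\nu$.

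At $p$, let $T_{p,j}$ be the Hecke operator with eigenvalue $p^{a_1+\dots+a_j}\tr(\wedge^jc_p)$, for $j\le m$ and with $a_m=0$. By the triangularity of the Satake transform, it is $p^{\lambda_1+\dots+\lambda_j}$ times an integral combination of double cosets bounded by the highest weights of $\wedge^j$. So it preserves $\MM$. It follows that the Newton polygon of $c_p$ lies above the polygon with slopes $\pm a_1,\dots,\pm a_m$, and that $T_{p,n}$ is a unit exactly when the two meet at abscissa $n$. Let $e_p=\lim_r T_{p,n}^{r!}$.

\subsection{Results from the endoscopic classification}
We collect the known results on $G$ that we will use.

\begin{theorem}\label{t:known}
Let $\Pi$ be an automorphic representation of $G(\A)$ whose weight at infinity is $\mu=(\mu_1,\dots,\mu_m)$.
\begin{enumerate}
\item \textup{(\cite{Ar,Ta})} $\Pi$ has an Arthur parameter $\psi=\boxplus\tau_i[d_i]$. If all $d_i=1$, then each $\Pi_\ell$ belongs, up to conjugation by $\Or(V)$, to the $L$-packet of $\psi_\ell$. If $\psi=\tau\boxplus\chi$ with $\tau$ cuspidal on $\GL_{2n+1}$, then $\Pi$ has multiplicity one.
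\item \textup{(\cite{BLGGT,BC11,Ca})} If $\mu_m\neq0$, there is a semisimple $\rho_\Pi:G_\Q\to\Or_{2m}(\bar\Q_p)$ attached to $\psi$. It is de Rham with weights $\pm(\mu_i+m-i)$. If all $d_i=1$, then for every $\ell$, including $p$, the representation $\Pi_\ell$ is tempered and its parameter is the Frobenius semisimple Weil--Deligne representation of $\rho_\Pi$. Temperedness also holds for the parameters $\tau\boxplus\chi$ of part 1.
\item \textup{(\cite{Ar,Xu})} If $\Pi_\ell$ is a subquotient of a principal series, then the Weil group acts on its parameter as on the parameter of the inducing character. If that character is unitary, the monodromy operator is zero.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:ram}
Let $\ell\mid D$, and let $\Pi_\ell$ be an irreducible tempered representation with a non-zero $(K_\ell,\eta_\ell)$-eigenspace. Then this eigenspace is a line, and $\Pi_\ell$ is determined by its parameter. The parameter has no monodromy, and its restriction to $I_\ell$ is $1^{2n+1}\oplus\chi$.
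\end{lemma}
\begin{proof}
The non-trivial character of $K_\ell/K_\ell^0$ extends to $G(\Q_\ell)$ as an unramified character of the spinor norm. So we may assume that $\eta_\ell$ is trivial on $K_\ell$. The group is residually split, so all parameters of its Iwahori--Hecke algebra equal $\ell$. By Macdonald's Plancherel formula \cite[Chapter V]{Ma}, $\Pi_\ell$ is then the spherical constituent of a unitary unramified principal series. Now apply part 3 of Theorem~\ref{t:known}.
\end{proof}

\subsection{The inner product formula}

\begin{proposition}\label{p:rallis}
Assume \textup{(H1)} and that $\sigma$ is irreducible. The forms in $\MM\otimes\C$ with parameter $c_\ell(F)\oplus\chi(\ell)$ at almost all $\ell$ form a line, contained in $\MM^+\otimes\C$. For $\varphi\neq0$ in this line we have $\theta(\varphi)=\kappa F$, with $\kappa\ne0$ and
\[
 \kappa^2\doteq\Lambda(F,\chi)\,[\varphi,\varphi].
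\]
\end{proposition}
\begin{proof}
By Theorem~\ref{t:known} and Lemma~\ref{l:ram}, the space in question has dimension at most one. Let $w$ be a real polynomial in $W\otimes\C$ with $(w,w)=1$, and put $\Phi_\infty(x)=w(x)e^{-\pi\tr(x,x)}$. Since $w$ is harmonic, $\|\Phi_\infty\|^2\doteq\pi^{-|\lambda|}$, where $|\lambda|=\sum\lambda_i$. Let $\xi$ be the theta lift of $\bar f$ to $\Or(V)$ with respect to $\Phi_\infty\otimes\Phi$. We give $\Sp_{2n}(\Z_\ell)$ and $\Or(V)(\Q)\backslash\Or(V)(\A)$ volume one.

As $V$ is anisotropic, the Siegel--Weil formula \cite{KR} expresses $\|\xi\|^2$ as a doubling integral \cite{PSR} at $s=\frac12$. The primes not dividing $D$ contribute
\[
 L(1,F,\chi)\Big/\Bigl(L(m,\chi)\prod_{j=1}^n\zeta^{D}(2j)\Bigr),
\]
where $\zeta^D$ omits the Euler factors at $D$. By Lemma~\ref{l:Phi}, a prime $\ell\mid D$ contributes $\|\Phi_\ell\|^2$, which restores those Euler factors. By \cite{KV}, $\Phi_\infty$ and $f$ are corresponding vectors in two copies of the same holomorphic discrete series. So by Schur orthogonality the real place contributes $\|\Phi_\infty\|^2/d$, where $d$ is the formal degree. Up to a power of $2$,
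\[
 d=\pi^{-nm/2}\dim(r_k)\prod_{i\le j\le n}(a_i+a_j),
\]
so $d\doteq\pi^{-nm/2}$ by (H1). Therefore
\begin{equation}\label{e:xi}
 \|\xi\|^2\doteq\frac{\pi^{nm/2-|\lambda|}\,L(1,F,\chi)\,\langle F,F\rangle}{L(m,\chi)\prod_{j=1}^n\zeta(2j)} .
\end{equation}
This is non-zero by \cite{JS}. The lift is $\Or(V)(\R)$-equivariant in $w$, so it defines a non-zero element of $\MM^+\otimes\C$, whose parameters are given by \eqref{e:eichler}. This proves the first assertion. The same computation applies to every cusp form with the eigenvalues of $F$, so these forms inject into a line and are multiples of $F$.

Both sides of the required formula are quadratic in $\varphi$, so we may assume that $\varphi_\C(h)=h_p\varphi(h)$ takes values in real polynomials. The form $\theta(\varphi)$ is cuspidal: otherwise the Zharkovskaya relation would give it the Satake parameters $\ell^{\pm a_n}$, whereas $F$ is tempered. So $\theta(\varphi)=\kappa F$ with $\kappa$ real. Moreover $\xi$ is a multiple of $\xi_0(h)=\nu(h)(\varphi_\C(h_f),h_\infty w)$.

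Let $\mathsf m$ be the mass of the genus of $L$. The dimension of $W$ is prime to $p$. Schur orthogonality on $\Or(V)(\R)$ and the adjointness of the two theta lifts give
\[
 \|\xi_0\|^2\doteq[\varphi,\varphi]/\mathsf m,\qquad\langle\xi,\xi_0\rangle\doteq\kappa\langle F,F\rangle/\mathsf m .
\]
Hence $\kappa^2\langle F,F\rangle^2\doteq\mathsf m\,[\varphi,\varphi]\,\|\xi\|^2$. By the Smith--Minkowski--Siegel formula,
\[
 \mathsf m\doteq\pi^{-m^2}L(m,\chi)\prod_{j=1}^n\zeta(2j).
\]
Here the Euler factors of $\zeta(2j)$ at $\ell\mid D$ come from the order of $\Or(U)$. We combine this with \eqref{e:xi} and note that $m^2+|\lambda|-nm/2=e$.
\end{proof}

\section{Galois deformations}\label{s:gal}
From now on we assume (H1)--(H3). In this section we study the deformations of $\rho=\sigma\oplus\chi$ inside $\Or_{2m}$, keeping track of the outer automorphism.

\subsection{The deformation ring and its involution}
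We choose an orthonormal basis of $\OO^{2m}$ adapted to the decomposition of $\rho$, and put $z=\mathrm{diag}(1,\dots,1,-1)$. This element centralizes $\rho$. Its eigenspaces on $\g=\mathfrak{so}_{2m}(\OO)$ are
\[
 \g^+=\wedge^2\sigma,\qquad\g^-=\sigma\otimes\chi .
\]
By (H2) and weak admissibility, $\sigma|_{G_p}$ has a saturated isotropic subrepresentation $X$ with weights $a_1,\dots,a_n$. In $\rho$, the quotient $X^\perp/X$ is unramified of rank $2$.

Let $\fp\subset\g$ be the stabilizer of $X$, and let $\fn$ be its nilradical. The graded pieces of $\fn$ are $\wedge^2X$ and $X\otimes X^\perp/X$. They are crystalline with weights in $[2,p-2]$. By Fontaine--Laffaille theory $\bar\fn$ has no constituent $1$ or $\bar\varepsilon$. Thus
\begin{equation}\label{e:van}
 H^0(G_p,\bar\g/\bar\fp)=0,\qquad H^2(G_p,\bar\fn)=0 .
\end{equation}
Likewise $\bar X$ and $\bar\rho/\bar X$ have no common constituent, since $2a_1\le p-2$.

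Let $Q$ be a finite set of primes not dividing $pD$. We consider lifts $\rho_A:G_\Q\to\Or_{2m}(A)$ of $\bar\rho$, unramified outside $pD$ and $Q$, up to conjugation by elements that reduce to $1$. We impose some of the following conditions.
\begin{enumerate}
\item[(D1)] For $\ell\mid D$, the group $\rho_A(I_\ell)$ has order $2$.
\item[(D2)] There is a $G_p$-stable isotropic direct summand $X_A$ lifting $\bar X$.
\item[(D3)] $X_A$ is Fontaine--Laffaille with weights in $[0,p-2]$, and $X_A^\perp/X_A$ is unramified.
\end{enumerate}
The summand $X_A$ is unique by \eqref{e:van}, and $H^0(G_\Q,\bar\g)=0$. So there is a universal ring $R_Q^\flat$ for (D1) and (D2), with a quotient $R_Q$ for all three conditions. We put $R=R_\emptyset$, and write $x:R\to\OO$ for the point given by $\rho$. Conjugation by $z$ induces an involution $c$ of each of these rings. Superscripts $\pm$ denote its eigenspaces.

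\begin{lemma}\label{l:traces}
Let $B$ be $R_Q^\flat$ or $R_Q$.
\begin{enumerate}
\item $B^+$ is topologically generated by the traces of the universal representation.
\item A point $y:B\to\bar\Z_p$ kills $B^-$ if and only if $\rho_y$ is reducible. In that case $\rho_y=\sigma_y\oplus\chi$, where $\sigma_y$ lifts $\bar\sigma$.
\item The $G_p$-module $X_B$ descends to a free $B^+$-module $X^+$.
\item Any continuous $\rho':G_\Q\to\Or_{2m}(\bar\Q_p)$ with semisimplified reduction $\bar\rho$ is conjugate to a lift of $\bar\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B'\subset B^+$ be the closed subalgebra generated by the traces, and let $\mathcal A=B'[\rho_B(G_\Q)]$. This is a Cayley--Hamilton algebra, stable under transposition, and $\bar\rho$ is multiplicity free. By \cite[Theorem 1.4.4 and Lemma 1.8.2]{BC09} it is a generalized matrix algebra with symmetric idempotents and diagonal blocks $M_{2n+1}(B')$ and $B'$. Since $p$ is odd, Hensel's lemma allows us to choose the matrix units in the first block compatibly with transposition. After an orthogonal change of basis congruent to $1$, we therefore have
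\[
 \mathcal A=\begin{pmatrix}M_{2n+1}(B')&\mathfrak b^{2n+1}\\ {}^t(\mathfrak b^{2n+1})&B'\end{pmatrix},\qquad \mathfrak b\cdot\mathfrak b\subset B',
\]
for a $B'$-submodule $\mathfrak b$ of the maximal ideal of $B$.

The representations $c(\rho_B)$ and $z\rho_Bz$ are conjugate by an orthogonal matrix congruent to $1$. This matrix commutes with the diagonal blocks of $\mathcal A$, so it equals $1$. Thus $\mathfrak b\subset B^-$. The entries of $\rho_B$ generate $B$ topologically, so $B'+\mathfrak b$ is dense in $B$. This proves part 1. If $y(\mathfrak b)\neq0$, then $y(\mathcal A)$ spans the full matrix algebra, and part 2 follows.

The map $b\mapsto z\,c(b)$ on $B^{2m}$ is a semilinear involution that commutes with $G_\Q$. It preserves $X_B$ by uniqueness, and it is trivial on $\bar X$. So $X_B$ has a basis of fixed vectors, which gives part 3.

For part 4, take a stable lattice $Y$ with $\varpi'Y^\vee\subset Y\subset Y^\vee$, where $\varpi'$ is a uniformizer of a field of definition. After adjoining $\sqrt{\varpi'}$, the lattice $Y+\sqrt{\varpi'}\,Y^\vee$ is self-dual. Its reduction has two distinct self-dual constituents, so a simple submodule is non-degenerate. The reduction is therefore their orthogonal sum.
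\end{proof}

\subsection{Tangent spaces}

\begin{lemma}\label{l:local}
The local conditions defining $R$ are formally smooth. For $\ell\mid D$ the tangent space is the unramified cohomology. At $p$ the tangent space is a sum $\mathcal L^+\oplus\mathcal L^-$ with $\mathcal L^\pm\subset H^1(G_p,\bar\g^\pm)$, and
\[
 \dim\mathcal L^+=h^0(G_p,\bar\g^+)+n^2,\qquad\dim\mathcal L^-=h^0(G_p,\bar\g^-)+n .
\]
If $\wp=\ker x$, then $\Hom\bigl((\wp/\wp^2)^\pm,E/\OO\bigr)=\Sel(\g^\pm)$.
\end{lemma}
\begin{proof}
At $\ell\mid D$ the image of inertia has order prime to $p$, and the assertions are standard.

At $p$, first consider lifts to the Levi quotient $\GL_n\times\Or_2$. The condition (D3) is formally smooth, and the dimension of its tangent space exceeds $h^0$ by $n(n-1)/2$, all in the even part \cite[\S2.4.1]{CHT}. By \eqref{e:van} there is no obstruction to lifting further to the parabolic subgroup, and $H^1(G_p,\bar\fp)$ injects into $H^1(G_p,\bar\g)$. The local Euler characteristic formula now adds $\dim\bar\fn^+=n(n+1)/2$ and $\dim\bar\fn^-=n$. This gives the dimensions.

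A lift to a finite $E$-algebra that satisfies (D2) and (D3) has a filtration with crystalline graded pieces whose weights strictly decrease. It is therefore semistable \cite[Proposition 1.28]{Ne}. The Frobenius slopes of different pieces differ by at least $a_n\ge2$, so it is crystalline. Hence the local tangent space at $x$ over $E$ is contained in $H^1_f(G_p,\g\otimes E)$. Both have dimension $h^0+n(n+1)$, so they are equal. By smoothness, the local condition with coefficients in $E/\OO$ is the image of the one over $E$, at every prime. This is the local condition of Bloch and Kato.
\end{proof}

\subsection{Taylor--Wiles primes}\label{s:TW}
Call a prime $q\nmid pD$ \emph{admissible of level $N$} if $q\equiv1\pmod{p^N}$, $\chi(q)=1$, and the eigenvalues $1,\gamma_{q,1}^{\pm1},\dots,\gamma_{q,n}^{\pm1}$ of $\bar\sigma(\Frob_q)$ are distinct. Then $\bar\rho(\Frob_q)$ has the eigenvalue $1$ twice. Nevertheless the point $\gamma_q=(\gamma_{q,1},\dots,\gamma_{q,n},1)$ of the maximal torus of $\SO_{2m}$ is regular, and has trivial stabilizer in the Weyl group.

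Consequently every lift of $\bar\rho|_{G_q}$ is conjugate into this torus \cite[\S5]{BHKT}. For $q\in Q$ we obtain characters $\psi_{q,1},\dots,\psi_{q,m}$ of $\Q_q^\times$ with values in $R_Q^\flat$. The element $z$ exchanges the two isotropic lines in the fixed plane of $\bar\rho(\Frob_q)$. So $c$ fixes $\psi_{q,i}$ for $i\le n$, and inverts $\psi_{q,m}$.

Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{q\in Q}(\F_q^\times)^m$. We choose generators $\delta_{q,i}$ of its cyclic factors, and let $c$ invert each $\delta_{q,m}$. The characters $\psi_{q,i}$ give a $c$-equivariant map $j:\OO[\Delta_Q]\to R_Q$. The quotient of $R_Q$ by the augmentation ideal is $R$.

\begin{proposition}\label{p:TW}
There is an integer $t\ge2$ such that, for every $N$, there is a set $Q_N$ of $t$ admissible primes of level $N$ and a $c$-equivariant surjection
\[
 R_\infty=\OO[[x_1,\dots,x_{nt},y_1,\dots,y_t]]\longrightarrow R_{Q_N},
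\]
where $c(x_i)=x_i$ and $c(y_i)=-y_i$.
\end{proposition}
\begin{proof}
Complex conjugation has trace $\pm1$ and determinant $1$ on $\sigma$, so its trace is $(-1)^n$. Since $\chi(-1)=(-1)^{n+1}$, its fixed spaces on $\bar\g^+$ and $\bar\g^-$ have dimensions $n^2$ and $n$. By Lemma~\ref{l:local}, these cancel the terms at $p$ in the Greenberg--Wiles formula. Each admissible prime contributes $n$ to the even part and $1$ to the odd part, and $\bar\g^H=0$. So it is enough to find primes that kill the dual Selmer groups in $H^1(\Q,\bar\g^\pm(1))$.

Since $H$ is absolutely irreducible and $p\ge4n+4$, we have $H^1(H,\F)=H^1(H,\wedge^2\bar\sigma)=0$ by \cite{GHTT}, and $H^1(H,\bar\sigma)=0$ by \cite{Gu}. In particular $H$ has no quotient of order $p$. As $\bar\sigma$ is unramified outside $p$ and $p\nmid D$, the group $H$ is also the image of the Galois group of $\Q(\sqrt D,\zeta_{p^N})$. Let $k_N$ be the extension of this field cut out by $\bar\sigma$. Inflation and restriction give $H^1(k_N/\Q,\bar\g(1))=0$.

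Let $\beta$ be a cocycle representing a non-zero class in $H^1(\Q,\bar\g^\pm(1))$. Then $\beta(G_{k_N})$ spans a non-zero $H$-module. By (H3) this module is not contained in $(h-1)\bar\g^\pm$ for some $h\in H$ with distinct eigenvalues. So there is an element $g$ that fixes $\sqrt D$ and $\zeta_{p^N}$, with $\bar\sigma(g)=h$ and $\beta(g)\notin(h-1)\bar\g^\pm$. By Chebotarev's theorem, $\beta$ has non-zero restriction at infinitely many admissible primes of level $N$. Any $t\geq2$ that is at least the total dimension of the dual Selmer groups will therefore do.
\end{proof}

\section{The structure of the Hecke module}
Let $\m$ be the maximal ideal attached to $\bar\rho$ in the algebra generated by the coefficients of the polynomials $\det(X-c_\ell)$, for $\ell\nmid pD$. Put $M=e_p\MM_\m$. By (H2), the line of Proposition~\ref{p:rallis} lies in $M\otimes\C$. The aim of this section is to identify $M$ with $R$.

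\subsection{Congruences to regular weights}

\begin{lemma}\label{l:hida}
Let $K'\subset K$ be a level with $K'_p=K_p$. Put $b=(p^2-1)p^N$ and $\mu=\lambda+(2b,\dots,2b,b)$. There are finite free $\OO$-modules $\NN_\lambda$ and $\NN_\mu$ of automorphic forms of weights $\lambda$ and $\mu$, of level $K'$ away from $p$ and with $\NN_\lambda$ independent of $N$, that have the following properties.
\begin{enumerate}
\item There are an embedding $e_p\MM(K')\otimes\bar\Q_p\hookrightarrow\NN_\lambda\otimes\bar\Q_p$ and an isomorphism $\NN_\lambda/\varpi^N\simeq\NN_\mu/\varpi^N$, equivariant for all Hecke operators away from $p$.
\item Suppose that $\Pi$ contributes to $\NN_\mu$ and that $\rho_\Pi$ lifts $\bar\rho$. Then all $d_i=1$, and $\rho_\Pi$ satisfies \textup{(D1)} and \textup{(D2)}. The representation $X_\Pi\otimes\varepsilon^{-2b}$ is crystalline with weights $a_1,\dots,a_n$. The trace of any $g\in I_p$ on $X_\Pi^\perp/X_\Pi$ is an element of $2+p^N\OO$ that does not depend on $\Pi$.
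\end{enumerate}
\end{lemma}
\begin{proof}
Let $P\subset G_{/\Z_p}$ be a parabolic subgroup with Levi factor $\GL_n\times\SO_2$. Take the forms of weight $\mu$ whose level at $p$ is the corresponding parahoric subgroup. Let $\NN_\mu$ be the summand on which the normalized operator $U_p$ of $\mathrm{diag}(pI_n,I_2,p^{-1}I_n)$ is invertible, and define $\NN_\lambda$ in the same way.

Modulo $\varpi^N$, a power of $U_p$ lowers the level from $p^N$ to $p$, and contracts the coefficient module onto the representation of the Levi factor with the same highest weight. So $\NN_\mu/\varpi^N$ depends only on that representation modulo $\varpi^N$. This is Hida's independence of weight \cite{Hi95}; reduction commutes with taking forms because the groups $\Gamma_h$ have order prime to $p$. The two Levi representations differ by a character that is trivial modulo $p^N$, and this gives the isomorphism in part 1.

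We next record a local fact. Let $\pi_P$ be an irreducible spherical representation of the Levi factor. Suppose that the valuations of its $\GL_n$-parameters are at most $-s-2$, and those of its $\SO_2$-parameters lie in $[-s,s]$, for some $s\ge0$. Then no root outside the Levi factor is a point of reducibility, and the stabilizer of the parameter lies in the Weyl group of the Levi factor. Hence the representation induced from $\pi_P$ is irreducible \cite[\S8]{Lu}. This applies with $s=0$ to the eigenforms in $e_p\MM(K')$, by the discussion of Newton polygons in Section~\ref{s:forms}. Their Jacquet modules therefore contain a unit eigenvalue of $U_p$, which gives the embedding.

Let $\Pi$ be as in part 2. A summand with $d_i>1$ would give two constituents of $\bar\rho$ of the same dimension, so all $d_i=1$. Lemma~\ref{l:ram} gives (D1). The representation $\rho_\Pi$ is semistable at $p$, and the unit eigenvalue of $U_p$ says that its Newton and Hodge polygons meet at abscissa $n$. So the local fact applies with $s=b$. It shows that $\Pi_p$ is spherical, and thus $\rho_\Pi$ is crystalline. Weak admissibility gives an isotropic subrepresentation $X_\Pi$ with weights $a_i+2b$. Its reduction is Fontaine--Laffaille with weights $a_i$, so it is $\bar X$.

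Finally, $X_\Pi^\perp/X_\Pi$ is an orthogonal plane with unramified determinant. Over $\Q_p(\sqrt D)$ it is the sum of a crystalline character and its inverse. On inertia that character is $\varepsilon^{\pm b}$ if $\chi(p)=1$, and the $b$-th power of the quotient of the two Lubin--Tate characters if $\chi(p)=-1$. This gives the last assertion.
\end{proof}

\subsection{Hecke modules at Taylor--Wiles level}
Let $Q$ be a set of admissible primes. For $q\in Q$ the group $G$ is split at $q$; let $T$ be a split maximal torus. Let $K_0(Q)\subset K$ have Iwahori level at $Q$, and let $K_1(Q)$ be the kernel of $K_0(Q)\to\Delta_Q$. The Hecke operators of dominant elements extend to an action of $T(\Q_q)$ on the forms of these levels. In characteristic zero this is the action on Jacquet modules.

Let $M_Q$ be the localization of $e_p\MM(K_1(Q))$ at $\m$, with the primes of $Q$ omitted, and at the unramified residual characters $\gamma_q$ of the groups $T(\Q_q)$. The reflection that inverts the last coordinate of $T$ normalizes $K_1(Q)$ and fixes $\gamma_q$. So $c$ acts on $M_Q$, compatibly with its action on $\Delta_Q$.

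\begin{lemma}\label{l:free}
The module $M_Q$ is free over $\OO[\Delta_Q]$. The trace to level $K$ identifies its module of coinvariants with $M$, compatibly with $c$ and the Hecke operators.
\end{lemma}
\begin{proof}
The groups $\Gamma_h$ have order prime to $p$. So $\MM(K_1(Q))$ is free over $\OO[\Delta_Q]$, and the trace identifies its coinvariants with $\MM(K_0(Q))$.

Since $q\equiv1\pmod p$, the Iwahori--Hecke algebra over $\F$ is the group algebra of $X_*(T)\rtimes\mathcal W$, where $\mathcal W$ is the Weyl group \cite[\S7]{BHKT}. As $\gamma_q$ has trivial stabilizer, the part of any module supported on the orbit of $\gamma_q$ is induced from its $\gamma_q$-part. Hence the trace maps the $\gamma_q$-part isomorphically onto the spherical vectors with Satake parameter $\gamma_q$. By Nakayama's lemma the same holds over $\OO$.

It remains to see that omitting $Q$ from $\m$ does not change $M$. By Lemma~\ref{l:hida}, every residual eigensystem in $e_p\MM$ has a Galois representation, so this follows from Chebotarev's theorem. The characteristic polynomial of $\gamma_q$ determines its $\mathcal W$-orbit, because its last coordinate is $1$.
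\end{proof}

\begin{proposition}\label{p:action}
The ring $R_Q^+$ acts on $M_Q$, and characteristic polynomials of Frobenius elements act as the Hecke polynomials. For $q\in Q$ and $i\le n$, the operator $\delta_{q,i}$ acts as $j(\delta_{q,i})$, and $\delta_{q,m}+\delta_{q,m}^{-1}$ acts as $j(\delta_{q,m}+\delta_{q,m}^{-1})$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{l:hida} with $K'=K_1(Q)$, and localize as in the definition of $M_Q$. Let $\mathbb T_\lambda$ and $\mathbb T_\mu$ be the algebras generated on the two modules by the coefficients of the Hecke polynomials away from $pD$ and $Q$. They are reduced and $\OO$-flat.

By Lemma~\ref{l:hida} and part 4 of Lemma~\ref{l:traces}, each eigensystem of $\mathbb T_\mu$ comes from a point of $R_Q^\flat$. Part 1 of Lemma~\ref{l:traces} then gives a surjection $(R_Q^\flat)^+\to\mathbb T_\mu$. The module $X^+\otimes\mathbb T_\mu\otimes\varepsilon^{-2b}$ is a lattice in a crystalline representation with weights in $[0,p-2]$. The trace of each $g\in I_p$ on $X^\perp/X$ lies in $(R^\flat_Q)^+$ and maps into $2+p^N\OO$.

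Suppose that $T(\Q_q)$ acts on an eigenform of weight $\mu$ by the character $(\chi_1,\dots,\chi_m)$. By Theorem~\ref{t:known}, the characters $\chi_i^{\pm1}$ agree with the $\psi_{q,i}^{\pm1}$ up to order. Comparing reductions, we get $\chi_i=\psi_{q,i}$ for $i\le n$, and $\chi_m=\psi_{q,m}^{\pm1}$. So the identities for the diamond operators hold in weight $\mu$.

Now reduce modulo $\varpi^N$ and let $N$ tend to infinity. The resulting maps are compatible, since they agree on traces. We obtain a homomorphism $(R_Q^\flat)^+\to\mathbb T_\lambda$ for which the diamond identities hold, $X^+\otimes\mathbb T_\lambda$ is Fontaine--Laffaille, and $I_p$ has trace $2$ on $X^\perp/X$.

Any $\bar\Q_p$-point of $\mathbb T_\lambda$ extends to $R_Q^\flat$. At such a point $I_p$ acts on $X^\perp/X$ through the torus $\SO_2$ with trace $2$, hence trivially. So (D3) holds there. As $\mathbb T_\lambda$ is reduced and $\OO$-flat, the homomorphism factors through $R_Q^+$. We conclude with the embedding of Lemma~\ref{l:hida}.
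\end{proof}

Note that the sign in $\chi_m=\psi_{q,m}^{\pm1}$ may depend both on $q$ and on the eigenform. For this reason we do not yet know that the whole even part of $\OO[\Delta_Q]$ acts through $R_Q^+$.

\subsection{Patching}
Put $R_0=R/R^-R$. It is a quotient of $R^+$, and $x$ factors through it.

\begin{theorem}\label{t:RT}
The rings $R$ and $R_0$ are finite flat complete intersections over $\OO$, and the local ring of $R[1/p]$ at $x$ is $E$. The module $M^+$ is free of rank one over $R^+$.
\end{theorem}
\begin{proof}
Let $S_\infty=\OO[[\Z_p^{mt}]]$, with augmentation ideal $\fa$. As coordinates we take the $nt$ even elements $\delta_{q,i}-1$ with $i\le n$, which we call $s_1,\dots,s_{nt}$, and the $t$ odd elements $\delta_{q,m}-\delta_{q,m}^{-1}$, which we call $w_1,\dots,w_t$. Put $A=R_\infty^+$. This is a normal domain of dimension $1+mt$.

We apply the patching construction of Taylor--Wiles and Diamond \cite{TW,Di} to the rings $R_{Q_N}$ and the modules $M_{Q_N}$, together with their involutions. By Proposition~\ref{p:TW}, Lemma~\ref{l:free} and Proposition~\ref{p:action}, it produces the following objects.
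\begin{itemize}
\item A $c$-equivariant local homomorphism $j:S_\infty\to R_\infty$ and a $c$-stable ideal $J\subset R_\infty$, with $R_\infty/(J+j(\fa)R_\infty)\simeq R$.
\item A finite free $S_\infty$-module $M_\infty$ with a semilinear involution, and an action of $A$ that commutes with both. The ideal $J\cap A$ acts as zero, and $M_\infty/\fa M_\infty\simeq M$ compatibly with $c$ and with $A\to R^+$.
\end{itemize}
Moreover, $s_i$ acts on $M_\infty$ as $j(s_i)$, and $w_i^2$ acts as $j(w_i)^2$.

\smallskip\noindent\emph{Step 1: $M_\infty$ is reflexive over $A$.}
The module $M_\infty$ is non-zero and finite free over $S'=\OO[[s_i,w_i^2]]$, and $S'$ acts through $A$. Since $\dim S'=\dim A$, it is a maximal Cohen--Macaulay $A$-module, hence reflexive and faithful. Therefore $J\cap A=0$. If $r\in J$ then $r\,c(r)\in J\cap A$, and so $J=0$. By faithfulness $A$, and with it $R_\infty$, is finite over $S'$. Thus $\varpi$, the $j(s_i)$ and the $j(w_i)$ form a regular sequence in $R_\infty$, and $R$ is a finite flat complete intersection. So is $R_0$, because it is finite over $\OO$ and is the quotient of $\OO[[x_1,\dots,x_{nt}]]$ by the images of the $nt$ elements $j(s_i)$.

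\smallskip\noindent\emph{Step 2: the signs are consistent.}
Let $C=A[w_1,\dots,w_t]\subset\End(M_\infty)$, and let $\fq\subset A$ be the prime ideal of $x$. Each $w_i^2$ lies in $\fq$, so $C_\fq$ is local. Its maximal ideal lies over $\fa$, and $C$ is finite over $S_\infty$. Hence the completion of $(M_\infty)_\fq$ is a direct summand of $M_\infty\otimes\hat S$, where $\hat S$ is the completion of $(S_\infty)_\fa$. It is therefore free over $\hat S$ of rank $\dim_E M_\fq$, and this rank is $1$ by Proposition~\ref{p:rallis}.

It follows that $C_\fq$ embeds in the domain $\hat S$. Since $C$ is torsion free over $A$, it is a domain, and $M_\infty$ has rank one over it. In this domain, the relations $w_i^2=j(w_i)^2$ give $w_1w_i=\pm j(w_1)j(w_i)$. Replacing some $j(w_i)$ by their negatives does not change the ideal $j(\fa)R_\infty$, so we may assume that all these signs are positive. Now $j(w_1)$ is odd and non-zero, so it generates the quadratic extension $\Frac R_\infty$ of $\Frac A$. We can thus identify $C$ with the subring $A[j(w_1),\dots,j(w_t)]$ of $R_\infty$, with $w_i=j(w_i)$.

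\smallskip\noindent\emph{Step 3: all of $R_\infty$ acts.}
Let $\mathfrak r$ be a prime of $A$ of height one. Since $w_1,w_2$ is a regular sequence in $R_\infty$, we have $w_i^2\notin\mathfrak r$ for $i=1$ or $i=2$. Every $r\in R_\infty^-$ can be written as $(rw_i)\,w_i^{-2}\,w_i$ with $rw_i\in A$, so it lies in $C_{\mathfrak r}$. Thus $R_\infty$ preserves $(M_\infty)_{\mathfrak r}$. By reflexivity $M_\infty$ is the intersection of these localizations, so it is an $R_\infty$-module.

It is maximal Cohen--Macaulay of rank one over the regular local ring $R_\infty$, hence free of rank one. Therefore $M$ is free of rank one over $R=R_\infty/\fa R_\infty$, and we may choose a generator that is an eigenvector for $c$. By Proposition~\ref{p:rallis}, $M_\fq$ is a line on which $c$ acts trivially. So $R_\fq=E$ and the generator is even. This gives $M^+\simeq R^+$.
\end{proof}

\section{Special values and Selmer groups}
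We identify $M^+$ with $R^+$ by Theorem~\ref{t:RT}. The Hecke operators act semisimply, so $R^+$ is reduced.

\subsection{The kernel of the theta lift}

\begin{lemma}\label{l:kernel}
The kernel of $\theta$ on $M^+$ is the kernel of $R^+\to R_0$.
\end{lemma}
\begin{proof}
Both kernels are saturated, so we may work over $\bar\Q_p$. Then $M^+$ has a basis of eigenforms $\varphi_y$, indexed by the points $y$ of $R^+$. By \eqref{e:eichler}, the non-zero $\theta(\varphi_y)$ are linearly independent. By Lemma~\ref{l:traces}, we must show that $\theta(\varphi_y)\ne0$ if and only if $\rho_y$ is reducible.

Suppose that $\theta(\varphi_y)\ne0$. If this form were not cuspidal, its Satake parameters would include $1,\ell^{a_n},\ell^{-a_n}$, by the Zharkovskaya relation. At an admissible prime $\ell$ these three are congruent, which is impossible. So $\theta(\varphi_y)$ is a cusp form, and has a standard Galois representation $\sigma'$. By \eqref{e:eichler}, $\rho_y$ has the same trace as $\sigma'\oplus\chi$, so it is reducible.

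Conversely, let $\rho_y=\sigma_y\oplus\chi$. Then $\sigma_y$ is an orthogonal lift of $\bar\sigma$, and it is unramified outside $p$ by (D1). By the proof of Lemma~\ref{l:local} it is crystalline, with the distinct weights $0,\pm a_i$. These lie in the Fontaine--Laffaille range, so $\sigma_y$ and $\sigma$ are potentially diagonalizable. Since $\bar\sigma$ is irreducible over $\Q(\zeta_p)$ and $p\ge2(2n+2)$, the representation $\sigma_y$ is automorphic by \cite[Theorem 4.2.1]{BLGGT} and quadratic base change. The corresponding cuspidal representation of $\GL_{2n+1}$ is self-dual and everywhere unramified. By Arthur's multiplicity formula \cite{Ar}, it is the transfer of an eigenform $F'$ of full level and weight $(k_1,\dots,k_n)$. Proposition~\ref{p:rallis}, applied to $F'$, shows that $\theta(\varphi_y)\neq0$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
Let $F$ be a cuspidal eigenform for $\Sp_{2n}(\Z)$ of weight $k_1\ge\dots\ge k_n\ge n+2$, with Fourier coefficients in $\OO$ that are not all divisible by $\varpi$. Let $\chi$ be the character of an odd fundamental discriminant $D$ with $(-1)^{n+1}D>0$, or let $\chi=1$ and $n\equiv3\pmod4$. Assume \textup{(H1)--(H3)}. Then $\Lambda(F,\chi)\in\bar\Q^\times$ and
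\[
 \ord\Lambda(F,\chi)=\len\Sel(\sigma\otimes\chi)-\len\Sel(\wedge^2\sigma)+2\,i(F,\chi),
\]
where all terms are finite.
\end{theorem}
\begin{proof}
The line of Proposition~\ref{p:rallis} is defined over $\bar\Q$, which gives the first assertion. Put $l^\pm=\len\Sel(\g^\pm)$. By Lemma~\ref{l:local}, the cotangent modules of $R$ and $R_0$ at $x$ have lengths $l^++l^-$ and $l^+$. They are finite by Theorem~\ref{t:RT}.

Let $\varphi\in R$ and $\varphi_0\in R_0$ generate the annihilators of $\ker x$ in the two rings. Each annihilator is a saturated $\OO$-submodule of rank one, and $\varphi\in R^+=M^+$. For a finite flat complete intersection, the congruence module and the cotangent module have the same length \cite[Appendix]{Wi}. Therefore
\begin{equation}\label{e:cong}
 \ord x(\varphi)=l^++l^-,\qquad\ord x(\varphi_0)=l^+ .
\end{equation}

The pairing on $M^+$ is perfect, and $R^+$ acts by self-adjoint operators. So $[\varphi,r]=x(r)[\varphi,1]$ for $r\in R^+$. As $\varphi$ is primitive, $[\varphi,1]$ is a unit. Hence
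\[
 \ord\,[\varphi,\varphi]=l^++l^- .
\]

By Lemma~\ref{l:kernel}, $\theta$ identifies $R_0$ with $\theta(M^+)$. By \eqref{e:eichler}, any multiple of $F$ in $\Theta_\chi$ already lies in $\theta(M^+)$, and these multiples correspond to $\OO\varphi_0$. So $\theta(\varphi_0)$ is a unit times $\varpi^{i(F,\chi)}F$. The image of $\varphi$ in $R_0$ is killed by $\ker x$, so by \eqref{e:cong} it is a unit times $\varpi^{l^-}\varphi_0$. Thus $\theta(\varphi)=\kappa F$ with
\[
 \ord\kappa=l^-+i(F,\chi).
\]
Proposition~\ref{p:rallis} now gives $\ord\Lambda(F,\chi)=2l^-+2i(F,\chi)-(l^++l^-)$, as required.
\end{proof}

\noindent\emph{Proof of Corollary \ref{c:intro}.}
By Theorem~\ref{t:main}, the right side of \eqref{e:BK} exceeds the left side by $2i(F,\chi)$. This is a non-negative even integer, and it vanishes exactly when $F\in\Theta_\chi$. Parts 1 and 2 follow. Part 3 follows from part 1, because $\Omega_F$ does not depend on $\chi$.\qed

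\end{document}
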